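\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\def\R{\mathbb R}
\def\Sp{\mathbb S}
\def\bE{\mathbf E}
\def\CW{\mathcal W}
\def\CH{\mathcal H}
\def\CC{\mathcal C}
\def\II{\mathrm{II}}
\def\clin{c_{\mathrm{lin}}}
\def\eps{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title{Invasion fronts for the harmonic map heat flow\\ and the minimality of $x/|x|$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study traveling waves of the harmonic map heat flow on a cylinder $M\times\R$ which invade a given harmonic map $\phi:M\to N$, in any dimension and without symmetry. For nondegenerate $\phi$ we find all the speeds at which an energy minimizing front exists. In terms of a variational threshold $c^\star$, they form the half-line $[c^\star,\infty)$ if $\phi$ is unstable. If $\phi$ is stable, the only speed is $c^\star$, provided that $c^\star>0$. For the identity of $\Sp^m$ we show that $c^\star=1$ if $m=2$ and $c^\star=2\sqrt{m-2}$ if $m\geq3$. This gives the exact range of exponents $\alpha$ for which $x/|x|$ minimizes $\int_{B^n}|x|^\alpha|\nabla u|^2$. Finally, we prove that $x/|x|$ minimizes the $p$-energy for every real $p\in[1,n)$, including the non-integer exponents for which the known reduction to the weighted energy breaks down.
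\end{abstract}

\section{Introduction}

Let $M$ be a compact Riemannian manifold and let $N\subset\R^L$ be a closed submanifold with second fundamental form $\II$. We are concerned with the harmonic map heat flow
\begin{equation}\label{flow}
\partial_tu-\Delta u=-\II_u(\nabla u,\nabla u)\quad\text{in }\R\times(M\times\R),
\end{equation}
and with its solutions of the form $u(t,x,z)=U(x,z-ct)$. The speed $c>0$ and the profile $U:M\times\R\to N$ are then related by
\begin{equation}\label{profile}
\Delta U+c\,\partial_zU=\II_U(\nabla U,\nabla U)\quad\text{in }M\times\R .
\end{equation}
The wave \emph{invades} a harmonic map $\phi:M\to N$ if $U(\cdot,z)\to\phi$ as $z\to+\infty$.

The state left behind by such a wave may lie in another homotopy class than $\phi$, and then the wave has to carry singularities. Waves of this kind were constructed by Bertsch, Muratov and Primi \cite{BMP} and by Bertsch and Primi \cite{BP1} when $M$ is a disc and $N=\Sp^2$. Those papers assume axial symmetry, which turns \eqref{profile} into a scalar equation with a comparison principle. In the same setting, Bertsch and Primi \cite{BP2} found weak traveling waves of \emph{every} speed. Thus \eqref{profile} does not select a speed by itself. Since \eqref{profile} is the Euler--Lagrange equation of the Dirichlet energy with weight $e^{cz}$, it is natural to ask for minimizers.

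\medskip
\emph{Question:} Given an arbitrary harmonic map $\phi$, at which speeds is it invaded by a front that minimizes the weighted energy?
\medskip

We answer this for every nondegenerate $\phi$ and for every local minimizer $\phi$. The question is connected with two classical subjects.
\begin{enumerate}
\item Brezis and Coron \cite{BC} and Jost \cite{Jo} showed that a nonconstant boundary datum $\partial B^2\to\Sp^2$ has harmonic extensions that minimize the energy in two different homotopy classes. We show that, whenever their energies differ, the larger one is invaded at exactly one speed, by a front with finitely many point defects.
\item If $M=\Sp^{n-1}$ and $|x|=e^z$, the weighted energy becomes $\int|x|^\alpha|\nabla u|^2$ with $\alpha=c+2-n$. The threshold speed of the identity map therefore decides for which $\alpha$ the map $x/|x|$ is a minimizer. This problem arose in the work of Hong \cite{Ho2} and Bourgoin \cite{Bo} on the $p$-energy of $x/|x|$. We solve both the weighted problem and the problem for the $p$-energy.
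\end{enumerate}

\section{Statement and discussion of the results}

\subsection{Assumptions and definitions}

Throughout, $(M,g)$ is smooth, compact and connected, of dimension $m\geq2$, with or without boundary. The target $N$ is smooth and closed, and $\Pi$ is the nearest point projection onto $N$, defined near $N$. We fix a smooth harmonic map $\phi:M\to N$, so that $\Delta\phi=\II_\phi(\nabla\phi,\nabla\phi)$. We write $\|\cdot\|$ for the norm of $L^2(M)$ and set
\[
\CH:=\{v\in H^1(M,N):v=\phi\text{ on }\partial M\},\qquad E(v):=\tfrac12\|\nabla v\|^2,\qquad \CW(v):=E(v)-E(\phi).
\]
The second variation of $E$ at $\phi$ is
\[
Q(\xi):=\int_M|\nabla\xi|^2-\II_\phi(\xi,\xi)\cdot\Delta\phi ,
\]
for $H^1$ fields $\xi$ tangent to $N$ along $\phi$ and vanishing on $\partial M$. Let $\lambda$ be its lowest eigenvalue, and put $\clin:=2\sqrt{\max\{-\lambda,0\}}$. We call $\phi$ \emph{isolated} if some $C^1$-neighborhood of $\phi$ in $\CH$ contains no other harmonic map. This holds if $\phi$ is \emph{nondegenerate}, that is, if $Q$ has trivial kernel.

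A \emph{curve} on an interval $I$ is a map $U:M\times I\to N$ which belongs to $H^1(M\times J)$ for all compact $J\subset I$ and satisfies $U(z):=U(\cdot,z)\in\CH$ for a.e.\ $z$. The map $z\mapsto U(z)$ is then continuous in $L^2$. We write $U'=\partial_zU$, and from now on $\nabla$ is the gradient on $M$ when applied to a curve. For $c>0$ let
\[
\bE_c(U;I):=\int_I\Big(\tfrac12\|U'(z)\|^2+\CW(U(z))\Big)e^{cz}\,dz .
\]
This is well defined in $(-\infty,+\infty]$ if $I$ is bounded above. By \eqref{quad} below, $\bE_c(U):=\bE_c(U;\R)$ is well defined and finite on
\[
X_c:=\Big\{U\text{ a curve on }\R:\ \int_\R\big(\|U'\|^2+\|U-\phi\|_{H^1(M)}^2\big)e^{cz}\,dz<\infty\Big\}.
\]
The \emph{threshold speed} of $\phi$ is
\[
c^\star:=\inf\{c>0:\ \bE_c\geq0\text{ on }X_c\}.
\]

\begin{definition}\label{def}
A \emph{minimizing front} of speed $c>0$ is a curve $U\not\equiv\phi$ on $\R$ with the following properties.
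\begin{itemize}
\item[(F1)] For every $T\in\R$, the quantity $\bE_c(U;(-\infty,T))$ is finite, and it is minimal among the curves $V$ on $(-\infty,T]$ with $V(T)=U(T)$.
\item[(F2)] $U(\cdot+T)\to\phi$ in $H^1(M\times(0,1))$ as $T\to+\infty$.
\end{itemize}
We denote by $\CC$ the set of speeds of minimizing fronts.
\end{definition}

No rate of convergence is required in (F2). By (F1), a minimizing front is a weak solution of \eqref{profile}.

\subsection{Existence}

\begin{theorem}[Main theorem]\label{T1}
We have $\clin\leq c^\star<\infty$, and the following statements hold.
\begin{enumerate}
\item \textbf{Lower bound.} $\CC\subset[c^\star,\infty)$.
\item \textbf{Pushed fronts.} If $c^\star>\clin$, then there is a minimizing front of speed $c^\star$ which minimizes $\bE_{c^\star}$ in $X_{c^\star}$.
\item \textbf{Stable case.} Let $\phi$ be a local minimizer of $E$ in $\CH$ for the $C^1$ topology. Then $\CC=\{c^\star\}$ if $c^\star>0$, and $\CC=\emptyset$ if $c^\star=0$.
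\item \textbf{Unstable case.} If $\lambda<0$ and $\phi$ is isolated, then $\CC=[c^\star,\infty)$.
\item \textbf{Positivity of the speed.} If $N$ is simply connected, then $c^\star>0$ if and only if $\phi$ does not minimize $E$ in $\CH$.
\end{enumerate}
\end{theorem}

If $\lambda>0$, then $\phi$ is a local minimizer by Lemma \ref{Lquad}. Hence items 3 and 4 determine $\CC$ for every nondegenerate $\phi$.

\subsection{Regularity and behavior at infinity}

\begin{theorem}\label{T2}
Let $U$ be a minimizing front of speed $c$.
\begin{enumerate}
\item $U$ is smooth outside a closed set $\Sigma$ of Hausdorff dimension at most $m-2$. It is smooth for large $z$, and $U(z)\to\phi$ in $C^\infty(M)$ as $z\to+\infty$.
\item Every sequence $T_k\to-\infty$ has a subsequence along which $U(\cdot+T_k)$ converges in $H^1(M\times J)$, for all compact $J$, to a weakly harmonic map $\psi\in\CH$ independent of $z$. Moreover,
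\begin{equation}\label{speed}
E(\phi)-E(\psi)=c\int_{M\times\R}|\partial_zU|^2>0 .
\end{equation}
\item If $m=2$, then $\psi$ is smooth and $\Sigma$ is finite. If in addition $\phi$ minimizes $E$ in its homotopy class relative to $\partial M$, then $\Sigma\neq\emptyset$.
\end{enumerate}
\end{theorem}

\subsection{The speed of the identity and the map $x/|x|$}

\begin{theorem}\label{T3}
Let $M=N=\Sp^m$ and let $\phi$ be the identity. Then $c^\star=1$ if $m=2$, and $c^\star=2\sqrt{m-2}$ if $m\geq3$.
\end{theorem}

Let $B^n$ be the unit ball of $\R^n$, let $u_0(x):=x/|x|$, and put
\[
E_{p,\alpha}(u):=\int_{B^n}|x|^\alpha|\nabla u|^p\,dx .
\]
We say that $u_0$ \emph{minimizes} $E_{p,\alpha}$ if it does so among all $u\in W^{1,p}_{\rm loc}(\overline{B^n}\setminus\{0\},\Sp^{n-1})$ with $u=u_0$ on $\partial B^n$.

\begin{corollary}\label{Cw}
Let $n\geq3$ and $\alpha>2-n$. Then $u_0$ minimizes $E_{2,\alpha}$ if and only if
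\[
\alpha\geq0\quad(n=3),\qquad\qquad \alpha\geq-\big(\sqrt{n-3}-1\big)^2\quad(n\geq4).
\]
Moreover, for $n\geq4$ and all $u\in H^1(B^n,\Sp^{n-1})$ with $u=u_0$ on $\partial B^n$,
\begin{equation}\label{stab}
\int_{B^n}|\nabla u|^2-\int_{B^n}|\nabla u_0|^2\geq\Big(\frac{n-4}{n-2}\Big)^2\int_{B^n}|\partial_ru|^2 ,
\end{equation}
and the constant is optimal.
\end{corollary}

For $p>2$, H\"older's inequality shows that $u_0$ minimizes $E_{p,0}$ as soon as it minimizes $E_{2,2-p}$. By Corollary \ref{Cw}, this criterion applies exactly when $n\geq4$ and $p\leq n-2\sqrt{n-3}$. The conclusion nevertheless holds for all $p$.

\begin{theorem}\label{T4}
Let $n\geq2$ and $1\leq p<n$. Then $u_0$ minimizes $E_{p,\alpha}$ for every $\alpha\geq0$. In particular, it minimizes the $p$-energy.
\end{theorem}

\subsection{Ideas of the proofs}

The weighted functional goes back to Fife and McLeod \cite{FM}. Its use to characterize a speed is developed in \cite{Mu,LMN,AK}. As Oliver-Bonafoux \cite{OB} does for Allen--Cahn systems, we regard the profile as a curve in $L^2$ and the energy of the cross-section as a lower semicontinuous potential.

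Two difficulties come from the constraint $U\in N$. First, curves cannot be truncated by interpolation. We reparametrize them instead. Second, $L^2$-small perturbations of $\phi$ may change its topology, so $\CW$ has no Taylor expansion in $L^2$. We show that the second variation still bounds $\CW$ from below on a whole $L^2$-ball. We can then normalize curves at their last exit from this ball, a device used for fronts in \cite{GR}. In the unstable case we perturb the data on a half-cylinder and translate, as Hardt and Simon \cite{HS} do for minimal cones.

For Theorem \ref{T3} we start from Lin's null Lagrangian \cite{Li}, with the $z$-derivative rescaled. When $m\geq4$ this leaves an error of no definite sign. We absorb it using two further null Lagrangians and the remainder in Lin's algebraic inequality.

For Theorem \ref{T4} we project the target onto random spheres of dimension $k=\lfloor p\rfloor$, following Coron and Gulliver \cite{CG}. The new point is to estimate the power $p/k$ of the Jacobian of the projected map. This quantity can be averaged by Jensen's inequality. It also has a sharp lower bound, which we obtain by the ball growth method of Jerrard \cite{Je} and Sandier \cite{Sa}.

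\subsection{Examples}

Let $m=2$ and $N=\Sp^2$, and suppose that $\phi$ minimizes $E$ in its homotopy class but not in $\CH$. This covers the larger Brezis--Coron solution for an arbitrary smooth boundary datum, whenever it is not an absolute minimizer. It also covers every nonconstant holomorphic map from a closed Riemann surface. By Theorems \ref{T1} and \ref{T2}, $\phi$ is invaded by a minimizing front, the speed is unique, and the front has a finite, nonzero number of point singularities.

For the identity of $\Sp^2$ there are explicit minimizing fronts, of speed $1$:
\begin{equation}\label{explicit}
U(x,z)=\frac{e^zx-a}{|e^zx-a|},\qquad a\in\R^3\setminus\{0\}.
\end{equation}

\section{Earlier literature and open problems}

\subsection{Traveling fronts}

For semilinear gradient systems in cylinders, fronts faster than the linear speed were constructed by Lucia, Muratov and Novaga \cite{LMN}. Oliver-Bonafoux and Risler \cite{OR} proved that a pushed or a pulled front exists for gradient systems on the line. Scalar fronts above the minimal speed are treated variationally in \cite{GMN}. In these works the target is linear and the profiles are smooth. For \eqref{flow}, the only constructions of singular fronts that we know are the axially symmetric ones in \cite{BMP,BP1,BP2}.

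We do not prove that the limit $\psi$ in Theorem \ref{T2} is independent of the subsequence, nor that minimizing fronts attract solutions of \eqref{flow}. We also do not know whether the wave of \cite{BMP} is minimizing among non-symmetric maps.

\subsection{The minimality of $x/|x|$}

For $p=2$ and $\alpha=0$, minimality is due to J\"ager and Kaul \cite{JK} ($n\geq7$), Brezis, Coron and Lieb \cite{BCL} ($n=3$), and Lin \cite{Li} (all $n$). In our notation, the arguments of \cite{JK} and \cite{Li} give $c^\star\leq2\sqrt m$ and $c^\star\leq m-1$, respectively. Neither is sharp for $m\geq4$. Bourgoin \cite{Bo} proved that $u_0$ minimizes $E_{p,\alpha}$ for integer $p$ and $\alpha\geq0$. He also showed that it does not minimize $E_{2,\alpha}$ for $\alpha$ near $2-n$ or, if $n\geq6$, for $\alpha$ slightly above $4-n$. Corollary \ref{Cw} determines the whole range.

For the $p$-energy, integer exponents were settled by Coron and Gulliver \cite{CG} and by Avellaneda and Lin \cite{AL}. The range $n-1<p<n$ is due to Hardt, Lin and Wang \cite{HLW}. The range $2\leq p\leq n-2\sqrt{n-1}$ is due to Wang \cite{Wa} and Hong \cite{Ho1}. Hong \cite{Ho2} stated the result for all $1<p\leq n-1$. For $p>2$, however, his proof rests on the assertion that $u_0$ minimizes $E_{2,2-p}$. Bourgoin \cite{Bo} disproved that assertion and recorded the case of non-integer $p\in(2,n-1)$ as open. We are not aware of a later proof.

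We leave open the exact range of negative $\alpha$ when $p\neq2$.

\section{Proofs of the general results}

\subsection{Preliminaries}

Let $v\in\CH$ and $h=v-\phi$. Split $h=h^\top+h^\perp$ into its parts tangent and normal to $N$ at $\phi$. Since $N$ is smooth and compact,
\begin{equation}\label{normal}
|h^\perp|\leq C|h|^2,\qquad h^\perp=\tfrac12\II_\phi(h^\top,h^\top)+O(|h|^3).
\end{equation}
As $\Delta\phi$ is normal, an integration by parts gives
\begin{equation}\label{quad}
\CW(v)=\tfrac12\|\nabla h\|^2-\int_Mh^\perp\cdot\Delta\phi,\qquad\Big|\CW(v)-\tfrac12\|\nabla h\|^2\Big|\leq C\|h\|^2 .
\end{equation}

\begin{lemma}\label{Lquad}
For every $\mu<\lambda$ there is $\delta>0$ such that $\CW(v)\geq\frac\mu2\|v-\phi\|^2$ for all $v\in\CH$ with $\|v-\phi\|\leq\delta$.
\end{lemma}

\begin{proof}
Otherwise there are $v_k=\phi+h_k\in\CH$ with $\|h_k\|\to0$ and $\CW(v_k)<\frac\mu2\|h_k\|^2$. By \eqref{quad}, the fields $\xi_k:=h_k/\|h_k\|$ are bounded in $H^1$. Along a subsequence, $h_k\to0$ a.e., and $\xi_k\to\xi$ weakly in $H^1$, strongly in $L^2$ and a.e. Thus $\|\xi\|=1$ and $\xi=0$ on $\partial M$.

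By \eqref{normal}, $\xi$ is tangent and $h_k^\perp/\|h_k\|^2\to\frac12\II_\phi(\xi,\xi)$ a.e. This convergence also holds in $L^1$, because the sequence is dominated by $C|\xi_k|^2$. Dividing the identity in \eqref{quad} by $\|h_k\|^2$, we obtain $Q(\xi)\leq\mu<\lambda$, a contradiction.
\end{proof}

We will use Hardy's inequality in the following form. If $U(z)\to\phi$ in $L^2$ as $z\to+\infty$, which is the case for $U\in X_c$, then for all $T\geq-\infty$
\begin{equation}\label{hardy}
\frac{c^2}4\int_T^\infty\|U-\phi\|^2e^{cz}\,dz\leq\int_T^\infty\|U'\|^2e^{cz}\,dz .
\end{equation}
This follows from Young's convolution inequality, since
\[
e^{cz/2}\|U(z)-\phi\|\leq\int_z^\infty e^{-c(s-z)/2}\,e^{cs/2}\|U'(s)\|\,ds .
\]
Let $X_c^0$ be the set of $U\in X_c$ which equal $\phi$ for large $z$.

\begin{lemma}\label{Lthr}
We have $\clin\leq c^\star<\infty$. For $c>0$ the following hold.
\begin{itemize}
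\item[(a)] $\bE_c\geq0$ on $X_c$ if and only if $c\geq c^\star$.
\item[(b)] If $\bE_c(U)\leq0$ for some $U\in X_c\setminus\{\phi\}$, then $c\leq c^\star$.
\item[(c)] If $\bE_c\geq0$ on $X_c^0$, then $\bE_c\geq0$ on $X_c$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{quad} and \eqref{hardy}, $\bE_c\geq0$ for large $c$, so $c^\star<\infty$. For $b>0$, the rescaling $\tilde U(z):=U(bz/c)$ is a bijection from $X_c$ to $X_b$, and
\begin{equation}\label{scale}
\frac bc\,\bE_b(\tilde U)=\bE_c(U)+\frac12\Big(\frac{b^2}{c^2}-1\Big)\int_\R\|U'\|^2e^{cz}\,dz .
\end{equation}
The right-hand side is continuous in $b$, and strictly increasing if $U\neq\phi$. This proves (a) and (b).

Let $\xi$ be a first eigenfield of $Q$ with $\|\xi\|=1$, and let $\eta\in C_c^\infty(\R)$. Then
\[
\bE_c\big(\Pi(\phi+t\eta\xi)\big)=\frac{t^2}2\int_\R(\eta'^2+\lambda\eta^2)e^{cz}\,dz+O(t^3).
\]
If $c^2/4+\lambda<0$, the integral is negative when $\eta$ is $e^{-cz/2}$ times a slowly varying cut-off function. Hence $c^\star\geq\clin$.

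To prove (c), let $U\in X_c$. Set $V_T=U$ for $z\leq T$ and $V_T=\phi$ for $z\geq T+1/c$. In between, set
\[
V_T(z):=U(s),\qquad z=T+\frac{1-e^{-c(s-T)}}c,\quad s\in[T,\infty).
\]
There $dz=e^{-c(s-T)}ds$ and $e^{cz}\leq e\cdot e^{cT}$, so that
\[
\int_T^{T+1/c}\big(\|V_T'\|^2+\|V_T-\phi\|_{H^1}^2\big)e^{cz}\,dz\leq e\int_T^\infty\big(\|U'\|^2+\|U-\phi\|_{H^1}^2\big)e^{cs}\,ds .
\]
Since $V_T$ is continuous in $L^2$ at $T+1/c$, it belongs to $X_c^0$. By \eqref{quad}, $\bE_c(V_T)\to\bE_c(U)$ as $T\to\infty$.
\end{proof}

\subsection{Regularity and the dissipation identity}

Fix $c>0$. A curve is \emph{locally minimizing} if it minimizes $\bE_c$ on every compact interval among curves with the same endpoints. It is then an energy minimizing map for the metric $e^{2cz/(m-1)}(g+dz^2)$, with smooth Dirichlet data on the lateral boundary. This notion is invariant under translations in $z$. We recall the regularity and compactness theorems for such maps \cite{SU1,SU2,HL,Lu}.

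\begin{proposition}\label{Preg}
Let $I$ be a bounded open interval.
\begin{itemize}
\item[(i)] A locally minimizing curve on $I$ is smooth outside a relatively closed set of Hausdorff dimension at most $m-2$. This set does not meet $\partial M\times I$, and it is discrete if $m=2$.
\item[(ii)] A sequence of locally minimizing curves which is bounded in $H^1(M\times I)$ has a subsequence converging in $H^1(M\times J)$ for all compact $J\subset I$. The limit is minimizing in small balls and has the regularity stated in (i). If the limit is smooth, then on each $M\times J$ the maps are eventually smooth and converge in $C^\infty$.
\end{itemize}
\end{proposition}

Arguing by contradiction with (ii), we obtain the following consequence.
\begin{itemize}
\item[(R)] For all $\Lambda,\eps>0$ there is $\delta>0$ such that every locally minimizing curve on $(-2,2)$ with $\|U\|_{H^1(M\times(-2,2))}\leq\Lambda$ and $\sup_z\|U(z)-\phi\|\leq\delta$ satisfies $\|U-\phi\|_{C^2(M\times[-1,1])}\leq\eps$.
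\end{itemize}

\begin{lemma}\label{Lham}
Let $U$ be a locally minimizing curve on $(-\infty,T]$ with $\bE_c(U;(-\infty,T))<\infty$. Then
\[
K(z):=E(U(z))-\tfrac12\|U'(z)\|^2
\]
agrees a.e.\ with a locally absolutely continuous function on $(-\infty,T]$, which satisfies
\begin{equation}\label{ham}
K\geq0,\qquad K'=c\|U'\|^2,\qquad e^{cz}\big(K(z)-E(\phi)\big)=c\,\bE_c(U;(-\infty,z)).
\end{equation}
If $K(T)\leq E(\phi)$, then for all $z\leq T-1$
\begin{equation}\label{slab}
\int_{-\infty}^T\|U'\|^2\leq\frac{E(\phi)}c,\qquad\int_z^{z+1}\Big(\tfrac12\|U'\|^2+E(U)\Big)\leq\Big(1+\frac1c\Big)E(\phi).
\end{equation}
\end{lemma}

\begin{proof}
Write $\ell:=\frac12\|U'\|^2+E(U)$. Reparametrize $U$ by $z\mapsto z+t\eta(z)$, with $\eta\in C_c^\infty(-\infty,T)$. Differentiating the energy at $t=0$ gives
\[
\int(c\eta\ell+\eta'K)e^{cz}\,dz=0 .
\]
Hence $(e^{cz}K)'=ce^{cz}\ell$, which is equivalent to $K'=c\|U'\|^2$. Since $|K|\leq\ell$, both $e^{cz}K$ and its derivative are integrable near $-\infty$. Therefore $e^{cz}K(z)=c\int_{-\infty}^z\ell\,e^{cs}ds$, and \eqref{ham} follows. The bounds \eqref{slab} follow from \eqref{ham} and the identity $\ell=K+\|U'\|^2$.
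\end{proof}

If $U$ is a minimizing front, then $K$ is nondecreasing, and (F2) gives $K(+\infty)=E(\phi)$. Thus \eqref{slab} holds for every $T$.

\subsection{Proof of Theorem \ref{T2}}

Item 1 follows from (F2) and Proposition \ref{Preg}.

By \eqref{slab}, the translates $U(\cdot+T_k)$ are bounded in $H^1$ on bounded intervals. So a subsequence converges strongly to a weak solution $\psi$ of \eqref{profile}. Since $\int\|U'\|^2<\infty$, the limit is independent of $z$, and hence it is weakly harmonic on $M$. By strong convergence, $E(\psi)=K(-\infty)$. Integrating $K'=c\|U'\|^2$ gives \eqref{speed}. The integral there is positive because $U\not\equiv\phi$.

Now let $m=2$. The singular set of $\psi$ in $M\times\R$ is discrete and invariant under translations in $z$, so it is empty. By Proposition \ref{Preg}(ii), $\Sigma$ contains no sequence with $z\to-\infty$. Thus $\Sigma$ is compact and discrete, hence finite. If $\Sigma=\emptyset$, then $U$ provides a homotopy relative to $\partial M$ between maps which are $C^1$-close to $\psi$ and to $\phi$. So $\psi$ is homotopic to $\phi$ and has smaller energy. This is impossible if $\phi$ minimizes $E$ in its homotopy class.\qed

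\subsection{Proof of Theorem \ref{T1}}

The bounds on $c^\star$ are contained in Lemma \ref{Lthr}. We will use the following observation twice:
\begin{equation}\label{obs}
\text{if }c\geq c^\star,\ U\in X_c\setminus\{\phi\}\text{ and }\bE_c(U)\leq0,\text{ then }U\text{ is a minimizing front.}
\end{equation}
Indeed, $U$ then minimizes $\bE_c$ in $X_c$, by Lemma \ref{Lthr}(a). A competitor of finite energy in (F1), continued by $U$, belongs to $X_c$. This gives (F1), and (F2) holds for all elements of $X_c$.

\medskip\noindent\textbf{Lower bound.}
Let $U$ be a minimizing front of speed $c$, and let $V\in X_c^0$. A translation multiplies $\bE_c$ by a positive constant, so we may assume that $V=\phi$ for $z\geq0$. For large $T$, compare $U(\cdot+T)$ on $(-\infty,1]$ with the curve equal to $V$ for $z\leq0$ and to $\Pi\big(\phi+z(U(T+1)-\phi)\big)$ for $0\leq z\leq1$. By \eqref{ham} and Theorem \ref{T2},
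\[
\frac{e^c}c\big(K(T+1)-E(\phi)\big)\leq\bE_c(V)+o(1)\qquad\text{as }T\to+\infty .
\]
The left-hand side tends to $0$, so $\bE_c(V)\geq0$. By Lemma \ref{Lthr}(c) and (a), $c\geq c^\star$.

\medskip\noindent\textbf{Pushed fronts.}
Choose $\clin<c_0<c_1<c_2<\dots$ with $c_k\to c^\star$. For $k\geq1$, choose $U_k\in X_{c_k}$ with $\bE_{c_k}(U_k)<0$. Let $\delta$ be given by Lemma \ref{Lquad} for $\mu=-c_0^2/4<\lambda$. If $\|U_k-\phi\|\leq\delta$ on $(T,\infty)$, then \eqref{hardy} yields
\begin{equation}\label{tail}
\bE_{c_k}(U_k;(T,\infty))\geq\frac12\Big(1-\frac{c_0^2}{c_1^2}\Big)\int_T^\infty\|U_k'\|^2e^{c_kz}\,dz\geq0 .
\end{equation}
Since $\bE_{c_k}(U_k)<0$, this cannot happen with $T=-\infty$. After a translation we may therefore assume that
\[
\|U_k(0)-\phi\|=\delta,\qquad\|U_k(z)-\phi\|\leq\delta\quad\text{for }z\geq0 .
\]
By \eqref{tail},
\begin{equation}\label{neg}
\bE_{c_k}(U_k;(-\infty,T))<0\qquad\text{for all }T\geq0 .
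\end{equation}
Since $\CW\geq-E(\phi)$, we also have $\bE_{c_k}(U_k;(0,\infty))\leq E(\phi)/c_k$. Using \eqref{neg} on $(-\infty,0)$, and \eqref{tail}, \eqref{hardy} and \eqref{quad} on $(0,\infty)$, we get
\[
\sup_k\int_\R\big(\|U_k'\|^2+\|U_k-\phi\|_{H^1}^2\big)e^{c_kz}\,dz<\infty .
\]
A subsequence converges to some $U\in X_{c^\star}$, weakly in $H^1$ on bounded intervals. The trace at $z=0$ is compact in $L^2$, so $\|U(0)-\phi\|=\delta$. Lower semicontinuity in \eqref{neg} gives $\bE_{c^\star}(U;(-\infty,T))\leq0$ for all $T\geq0$. Hence $\bE_{c^\star}(U)\leq0$, and \eqref{obs} applies.

\medskip\noindent\textbf{Stable case.}
Here $\lambda\geq0$, so $\clin=0$, and a front of speed $c^\star$ exists if $c^\star>0$. It remains to show that every minimizing front $U$ has speed $c\leq c^\star$.

By Theorem \ref{T2}, $\CW(U(z))\geq0$ for large $z$. For such $z$, the function $D:=E(\phi)-K$ satisfies
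\[
0\leq D=\tfrac12\|U'\|^2-\CW(U)\leq\tfrac12\|U'\|^2=-\frac{D'}{2c}.
\]
Therefore $c\int_z^\infty\|U'\|^2=D(z)\leq Ce^{-2cz}$, and $\|U'\|^2e^{cz}$ is integrable. Since $\CW(U)\leq\frac12\|U'\|^2$, it follows from \eqref{hardy} and \eqref{quad} that $U\in X_c$. By \eqref{ham},
\[
c\,\bE_c(U)=-\lim_{z\to+\infty}e^{cz}D(z)=0 .
\]
Lemma \ref{Lthr}(b) gives $c\leq c^\star$.

\medskip\noindent\textbf{Unstable case.}
Fix $c\geq c^\star$, noting that $c^\star\geq\clin>0$. Choose $\eps$ so small that $\phi$ is the only harmonic map in $\CH$ within $C^1$-distance $\eps$ of $\phi$. Let $\delta$ be given by (R) for this $\eps$ and for the bound furnished by \eqref{slab}.

Suppose that a curve as in Lemma \ref{Lham}, with $K\leq E(\phi)$, satisfies $\|U-\phi\|\leq\delta$ on a half-line. We claim that its translates converge to $\phi$ in $C^1(M\times[0,1])$ at the infinite end of that half-line. Indeed, by (R) they are precompact in $C^1$. By \eqref{slab}, their limits are independent of $z$. These limits are harmonic maps within distance $\eps$ of $\phi$, so they equal $\phi$.

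Let $\xi$ be a first eigenfield of $Q$ and put $\phi_k:=\Pi(\phi+\xi/k)$. For large $k$ we have $E(\phi_k)<E(\phi)$ and $\|\phi_k-\phi\|<\delta$. By the direct method, there is a minimizer $U_k$ of $\bE_c(\cdot\,;(-\infty,0))$ among the curves with $U(0)=\phi_k$. Comparing it with the constant curve $\phi_k$ and using \eqref{ham}, we find
\[
\bE_c(U_k;(-\infty,0))<0,\qquad K_k\leq K_k(0)\leq E(\phi_k)<E(\phi).
\]
In particular, $U_k$ does not converge to $\phi$ in $C^1$ at $-\infty$. By the claim, there is a largest $z_k<0$ with $\|U_k(z_k)-\phi\|=\delta$. After passing to a subsequence, one of two cases occurs.

\emph{Case 1: $z_k\to\bar z\in\R$.} By \eqref{slab}, the curves $U_k$ are equicontinuous in $L^2$, and a subsequence converges weakly to a curve $U$ on $(-\infty,0]$. It satisfies $U(0)=\phi$, $\|U(\bar z)-\phi\|=\delta$ and $\bE_c(U;(-\infty,0))\leq0$. We extend $U$ by $\phi$ and apply \eqref{obs}.

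\emph{Case 2: $z_k\to-\infty$.} By \eqref{slab}, a subsequence of $\tilde U_k:=U_k(\cdot+z_k)$ converges weakly to a curve $U$ on $\R$. It has finite energy on each $(-\infty,T)$, and
\[
\|U(0)-\phi\|=\delta,\qquad\|U(z)-\phi\|\leq\delta\quad\text{for }z\geq0 .
\]
By (R), the convergence holds in $C^1$ on compact subsets of $\{z\geq2\}$.

Let $T\geq2$ and let $V$ be a competitor in (F1). Continue $V$ on $[T,T+1]$ by
\[
\Pi\Big(U(z)+(z-T)\big(\tilde U_k(T+1)-U(T+1)\big)\Big).
\]
The minimality of $\tilde U_k$ and lower semicontinuity give
\[
\bE_c(U;(-\infty,T+1))\leq\bE_c(V;(-\infty,T))+\bE_c(U;(T,T+1)).
\]
This is (F1) for $T\geq2$, and hence for all $T$. The bound $K\leq E(\phi)$ passes to the limit for $z\geq2$, and it then holds everywhere by monotonicity. The claim now gives (F2).

In both cases $c\in\CC$. Together with the lower bound, this proves item 4.

\medskip\noindent\textbf{Positivity of the speed.}
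If $\phi$ minimizes $E$ in $\CH$, then $\CW\geq0$ and $c^\star=0$. Otherwise choose $v\in\CH$ with $\CW(v)<0$. The map $(1-z)v+z\phi$ belongs to $H^1(M\times(0,1),\R^L)$, and its trace takes values in $N$. As $N$ is simply connected, the extension theorem of Hardt and Lin \cite[Section 6]{HL} provides a map in $H^1(M\times(0,1),N)$ with the same trace. Continue it by $v$ for $z\leq0$ and by $\phi$ for $z\geq1$. The resulting curve satisfies $\bE_c(U)=\CW(v)/c+O(1)$ as $c\to0$. Hence $c^\star>0$.\qed

\section{Proofs of the results on $x/|x|$}

\subsection{A null Lagrangian and its remainder}

In this subsection and the next, $M=N=\Sp^m$ and $\phi(x)=x$. Let $U\in X_c^0$, and write
\[
U=\sigma x+v,\qquad\sigma:=U\cdot x,\qquad v\in T_x\Sp^m .
\]
For $\beta>0$, define an endomorphism $A$ of $\R^{m+1}$, depending on $(x,z)$, by
\[
Ax:=\beta U',\qquad A\tau:=\partial_\tau U\quad\text{for }\tau\in T_x\Sp^m .
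\]
Put
\[
S:=(\tr A)^2-\tr(A^2),\qquad\mathcal D:=|A|^2-\frac S{m-1}.
\]

\begin{lemma}\label{Lnull}
We have
\[
2\bE_c(U)=\int_{\Sp^m\times\R}\Big[(1-\beta^2)|U'|^2+\mathcal D-\Big(1-\frac{\beta c}{m-1}\Big)\big((m-1)|v|^2+2v\cdot\nabla\sigma\big)\Big]e^{cz}.
\]
\end{lemma}

\begin{proof}
Let $P:=\nabla v+\sigma I$, where $\nabla v$ is the covariant derivative. Since $\partial_\tau U=P\tau+\big(\tau\cdot(\nabla\sigma-v)\big)x$, we have
\[
S=(\tr P)^2-\tr(P^2)+2\beta\big[\sigma'\tr P-v'\cdot(\nabla\sigma-v)\big].
\]
Set
\[
F(z):=\int_{\Sp^m}\big(m\sigma^2+|v|^2-2v\cdot\nabla\sigma-m\big).
\]
We integrate by parts and use Bochner's identity $\int(\dv v)^2-\tr((\nabla v)^2)=(m-1)\int|v|^2$. This gives
\[
\int_{\Sp^m}\Big(\frac S{m-1}-m\Big)=F+\frac\beta{m-1}F'.
\]
This computation holds for smooth $\R^{m+1}$-valued maps, and it extends to $H^1$ by density.

The function $e^{cz}F$ belongs to $W^{1,1}(\R)$, so $\int F'e^{cz}=-c\int Fe^{cz}$. Since $\sigma^2+|v|^2=1$, we have $F=-\int\big((m-1)|v|^2+2v\cdot\nabla\sigma\big)$. It remains to note that
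\[
|U'|^2+|\nabla U|^2-m=(1-\beta^2)|U'|^2+\mathcal D+\frac S{m-1}-m .\qedhere
\]
\end{proof}

At points where $v\neq0$, we introduce
\[
s:=|v|,\qquad\nu:=v/s,\qquad\mathbf e:=-sx+\sigma\nu .
\]
Then $(U,\mathbf e)$ and $(x,\nu)$ are orthonormal bases of the same plane. Let $Z$ be the orthogonal complement of this plane, which has dimension $m-1$, and define
\[
a:=\mathbf e\cdot U',\qquad\rho:=\mathbf e\cdot\partial_\nu U-1,\qquad\mu:=\frac1{m-1}\sum_{i}\tau_i\cdot A\tau_i ,
\]
where $(\tau_i)$ is an orthonormal basis of $Z$. The derivatives of $U$ are orthogonal to $U$, and $x=\sigma U-s\mathbf e$ and $\nu=sU+\sigma\mathbf e$. Hence
\[
\sigma'=-sa,\qquad v\cdot\nabla\sigma=-s^2\rho,\qquad\dv v=\sigma\rho+(m-1)(\mu-\sigma).
\]
Consequently,
\begin{equation}\label{div}
\dv(|v|^2v)=s^2\big(3\sigma\rho+(m-1)(\mu-\sigma)\big).
\end{equation}

\begin{lemma}\label{Ldef}
We have $\mathcal D\geq0$ a.e. Where $v\neq0$,
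\[
\mathcal D\geq(\beta a+\mu s)^2+(1+\rho-\mu\sigma)^2 .
\]
\end{lemma}

\begin{proof}
The range of $A$ lies in $U^\perp$. Let $A_0$ and $A_1$ be the traceless symmetric part and the skew part of $A|_{U^\perp}$. A direct computation gives
\[
\mathcal D=|AU|^2+\frac m{m-1}|A_0|^2+\frac{m-2}{m-1}|A_1|^2\geq0 .
\]
Where $v\neq0$, we have $\mathbf e\cdot A_0\mathbf e=\frac{m-1}m(\mathbf e\cdot A\mathbf e-\mu)$. Since $A_0$ is traceless, $|A_0|^2\geq\frac m{m-1}(\mathbf e\cdot A_0\mathbf e)^2$. Therefore
\[
\mathcal D\geq(\mathbf e\cdot AU)^2+(\mathbf e\cdot A\mathbf e-\mu)^2 .
\]
The right-hand side is the squared length of the projection of $A^{T}\mathbf e-\mu\mathbf e$ onto the plane spanned by $U$ and $\mathbf e$. Computing this length in the basis $(x,\nu)$ gives the claim.
\end{proof}

\subsection{Proof of Theorem \ref{T3}}

\textbf{Lower bounds.}
The field $\xi(x)=e_1-x_1x$ satisfies $Q(\xi)=(2-m)\|\xi\|^2$. Hence $c^\star\geq\clin\geq2\sqrt{m-2}$.

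For $m=2$, let $U$ be given by \eqref{explicit}. Then $U-\phi$ and its derivatives are $O(e^{-z})$ at $+\infty$, so $U\in X_1$. With $y=e^zx$ we find
\[
\bE_1(U;(-\infty,\log R))=\int_{B_R}\big(|y-a|^{-2}-|y|^{-2}\big)\,dy=O(1/R).
\]
Thus $\bE_1(U)=0$, and $c^\star\geq1$ by Lemma \ref{Lthr}(b).

\medskip\noindent\textbf{Upper bounds.}
By Lemma \ref{Lthr}, it suffices to show that $\bE_c\geq0$ on $X_c^0$ for the claimed value of $c$. If $m=2$ or $m=3$, this value is $m-1$, and the inequality follows from Lemmas \ref{Lnull} and \ref{Ldef} with $\beta=1$. This is Lin's argument. By \eqref{obs}, the maps \eqref{explicit} are therefore minimizing fronts.

Now let $m\geq4$ and $c=2\sqrt{m-2}$. Choose
\[
\beta:=\frac2c,\qquad b:=1-\beta^2=\frac{m-3}{m-2},\qquad\eta:=\frac{2(m-3)}{(m-1)(m+2)},\qquad f:=\frac{2b}\beta(1-\sigma).
\]
Both $f'+cf$ and $\dv(|v|^2v)$ have zero integral against $e^{cz}$. By Lemma \ref{Lnull}, we thus have $2\bE_c(U)=\int\mathcal Q\,e^{cz}$, where
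\[
\mathcal Q:=b|U'|^2+\mathcal D-(m-3)|v|^2-(m+2)\eta\,v\cdot\nabla\sigma+f'+cf-\eta\dv(|v|^2v).
\]
We show that $\mathcal Q\geq0$ a.e. On $\{v=0\}$ we have $\sigma=\pm1$, and so $f'=0$ a.e.\ there. On this set $\mathcal Q=b|U'|^2+\mathcal D+cf\geq0$.

On $\{v\neq0\}$ we use Lemma \ref{Ldef} and the identities $f'=2bsa/\beta$ and $cf=4(m-3)(1-\sigma)$. Set
\[
t:=\mu-1,\qquad r:=1+\rho-\mu\sigma,\qquad\gamma:=\eta s^2(m+2-3\sigma).
\]
Since $b+b^2/\beta^2=m-3$, the terms containing $a$ satisfy
\[
ba^2+(\beta a+\mu s)^2+\frac{2b}\beta sa\geq s^2\Big(\mu^2-\big(\beta\mu+\tfrac b\beta\big)^2\Big)=s^2\big(bt^2-(m-3)\big).
\]
Using \eqref{div} and $4(1-\sigma)-2s^2=2(1-\sigma)^2$, we obtain
\[
\mathcal Q\geq bs^2t^2+r^2+2(m-3)(1-\sigma)^2+\gamma\rho-\eta(m-1)s^2(\mu-\sigma).
\]
Substitute $\rho=r+t\sigma-(1-\sigma)$ and $\mu-\sigma=t+(1-\sigma)$. The last two terms become
\[
\gamma r-\eta s^2(1-\sigma)(m-1-3\sigma)\,t-\eta s^2(1-\sigma)(2m+1-3\sigma).
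\]
We now minimize over $r$ and $t$. With $y:=1+\sigma\in(0,2)$, so that $s^2=(1-\sigma)y$, the result is
\[
\mathcal Q\geq(m-3)(1-\sigma)^2\,(2-T_1-T_2-T_3),
\]
where
\[
T_1=\frac{2y(2m+4-3y)}{(m-1)(m+2)},\qquad T_2=\frac{(m-3)y^2(m+5-3y)^2}{(m-1)^2(m+2)^2},\qquad T_3=\frac{(m-2)s^2(m+2-3y)^2}{(m-1)^2(m+2)^2}.
\]
Since $m\geq4$, the function $T_1$ is increasing on $[0,2]$, so $T_1\leq8/(m+2)$. Also $0\leq y(m+5-3y)\leq2(m+2)$ and $0\leq m+2-3y\leq m+2$. Hence
\[
T_1+T_2+T_3\leq\frac8{m+2}+\frac{4(m-3)+(m-2)}{(m-1)^2}.
\]
The right-hand side equals $2$ for $m=4$. For $m\geq5$ it is at most $\frac87+\frac{25}{36}<2$. Thus $\mathcal Q\geq0$.\qed

\subsection{Proof of Corollary \ref{Cw}}

Put $m=n-1$ and $c=n-2+\alpha$. Given a competitor $u$ of finite energy, let $U(x,z):=u(e^zx)$ for $z\leq0$, and let $U=\phi$ for $z\geq0$. Then $U\in X_c^0$ and
\[
E_{2,\alpha}(u)-E_{2,\alpha}(u_0)=2\bE_c(U),\qquad\int_{B^n}|x|^\alpha|\partial_ru|^2=\int_\R\|U'\|^2e^{cz}\,dz .
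\]
Up to translation, every element of $X_c^0$ arises in this way. By Lemma \ref{Lthr}, $u_0$ minimizes $E_{2,\alpha}$ if and only if $c\geq c^\star$. Theorem \ref{T3} turns this condition into the stated range.

Now let $\alpha=0$ and $0<b\leq c$. By \eqref{scale} and Lemma \ref{Lthr}, inequality \eqref{stab} holds with the constant $1-b^2/c^2$ if and only if $b\geq c^\star$. The best constant is therefore
\[
1-\frac{4(n-3)}{(n-2)^2}=\Big(\frac{n-4}{n-2}\Big)^2 .
\]
\qed

\subsection{A lower bound for powers of the Jacobian}

Let $1\leq p<n$, and put $k:=\lfloor p\rfloor$ and $q:=p/k\in[1,2)$. For a map $w$ with values in a $k$-dimensional sphere, let $J(w)$ be the square root of the sum of the squares of the $k\times k$ minors of $\nabla w$. Restricting $w$ to an affine subspace does not increase $J(w)$. The map $w_0(y):=y/|y|$ on $\R^{k+1}$ has $J(w_0)=|y|^{-k}$.

\begin{lemma}\label{Lball}
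Let $w\in W^{1,p}_{\rm loc}(\R^{k+1},\Sp^k)$ be equal to $w_0$ outside $B_R$. Then
\[
\int_{B_R}J(w)^q\geq\int_{B_R}|y|^{-p}\,dy .
\]
\end{lemma}

\begin{proof}
Since $k\leq p<k+1$, the maps which are locally Lipschitz outside a finite set and have the same boundary values are strongly dense \cite{BZ}. As $J(w)^q\leq C|\nabla w|^p$, we may assume that $w$ is such a map. The degrees of its singular points add up to $1$.

Let
\[
G(r):=\int_{B_r}|y|^{-p}\,dy=\frac{|\Sp^k|\,r^{k+1-p}}{k+1-p}.
\]
This function is subadditive, because $0<k+1-p\leq1$. Call a closed ball of radius $r\geq0$ \emph{good} if the integral of $J(w)^q$ over it is at least $G(r)$. Define the degree of a ball as the sum of the degrees of the singular points that it contains.

Suppose that a ball of radius $r$ has nonzero degree and no singular point on its boundary $\Gamma$. Then $\int_\Gamma J(w)\geq|\Sp^k|$, and H\"older's inequality gives
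\[
\int_\Gamma J(w)^q\geq|\Sp^k|\,r^{k-p}=G'(r).
\]
Hence a good ball remains good under concentric expansion, as long as its degree stays nonzero.

Start with the singular points, regarded as disjoint good balls of radius $0$. If there are at least two balls, choose one of nonzero degree and expand it until it touches another. Two balls which intersect are contained in a ball whose radius is the sum of their radii. Merge intersecting balls in this way until the family is disjoint again. Each resulting ball contains balls with disjoint interiors which are good and whose radii add up to its own radius. So it is good, by subadditivity.

Each such step reduces the number of balls. We thus arrive at a single good ball, of degree $1$. Expand it to a good ball $B$, of radius $r$, which contains $B_R$. Then
\[
G(r)\leq\int_BJ(w)^q=\int_{B_R}\big(J(w)^q-|y|^{-p}\big)+\int_B|y|^{-p}.
\]
The last integral is at most $G(r)$, since $|y|^{-p}$ is radially decreasing. The lemma follows.
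\end{proof}

\subsection{Proof of Theorem \ref{T4}}

We first take $\alpha=0$. A competitor $u$ of finite energy belongs to $W^{1,p}(B^n,\Sp^{n-1})$, and we extend it by $u_0$. Let $V$ be a uniformly distributed $(k+1)$-dimensional subspace of $\R^n$, with orthogonal projection $\pi_V$, and write $\mathbb E$ for the average over $V$. Since $p<k+1$, the number
\[
\kappa:=\mathbb E\,|\pi_V\omega|^{-p},\qquad|\omega|=1,
\]
is finite. It does not depend on $\omega$.

By Fubini's theorem, for a.e.\ $V$ we have $\pi_Vu\neq0$ a.e.\ and $|\nabla u|/|\pi_Vu|\in L^p_{\rm loc}$. Approximating by $\pi_Vu/\max\{|\pi_Vu|,\eps\}$, we see that $u_V:=\pi_Vu/|\pi_Vu|$ belongs to $W^{1,p}_{\rm loc}$. Its gradient is
\begin{equation}\label{proj}
\nabla u_V=|\pi_Vu|^{-1}\pi_W\nabla u,\qquad W:=V\cap u^\perp .
\end{equation}
Outside $B^n$ we have $u_V=\pi_Vx/|\pi_Vx|$. So Lemma \ref{Lball} applies on almost every affine subspace parallel to $V$ that meets $B^n$. Integrating over these subspaces gives $\int_{B^n}J(u_V)^q\geq\int_{B^n}|\pi_Vx|^{-p}$. Hence
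\begin{equation}\label{low}
\int_{B^n}\mathbb E\,J(u_V)^q\geq\kappa\int_{B^n}|x|^{-p}\,dx .
\end{equation}

Fix $x$, and let $H:=\nabla u\,\nabla u^T$, regarded as a nonnegative quadratic form on $u(x)^\perp$. By \eqref{proj} and the Cauchy--Binet formula,
\[
J(u_V)^q=|\pi_Vu|^{-p}\det(H|_W)^{q/2}.
\]
The orthogonal maps fixing $u(x)$ preserve both the law of $V$ and the number $|\pi_Vu|$. They act transitively on the $k$-dimensional subspaces of $u(x)^\perp$. So $W$ is uniformly distributed among these subspaces and independent of $|\pi_Vu|$.

Let $e_k(H)$ be the $k$-th elementary symmetric function of the eigenvalues of $H$. It is the sum of the principal $k\times k$ minors of $H$ in any orthonormal basis, so
\[
\mathbb E\det(H|_W)=e_k(H)\Big/\binom{n-1}k .
\]
Since $q/2<1$, the inequalities of Jensen and Maclaurin give
\[
\mathbb E\,J(u_V)^q\leq\kappa\big(\mathbb E\det(H|_W)\big)^{q/2}\leq\kappa\Big(\frac{\tr H}{n-1}\Big)^{kq/2}=\kappa\,\frac{|\nabla u|^p}{(n-1)^{p/2}} .
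\]
Together with \eqref{low}, this proves
\[
E_{p,0}(u)\geq(n-1)^{p/2}\int_{B^n}|x|^{-p}\,dx=E_{p,0}(u_0).
\]

Finally, let $\alpha>0$ and $\theta:=(n-p)/(n-p+\alpha)<1$. Given a competitor $u$, put $\tilde u(x):=u(|x|^{\theta-1}x)$. In the variable $z=\log|x|$, this rescaling multiplies the $z$-derivative by $\theta$. Therefore $E_{p,\alpha}(u)\geq\theta E_{p,0}(\tilde u)$, with equality for $u=u_0$. The conclusion follows from the case $\alpha=0$.\qed

\end{document}
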